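\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\title{The fluctuation theorem for the Lorentz gas far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the planar periodic Lorentz gas with a constant field $E$ and a Gaussian thermostat
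throughout Wojtkowski's range of uniform hyperbolicity, with no smallness assumption on $E$. There are
finitely many steady states, each with positive entropy production, and they obey a dichotomy. If
every diverging beam of trajectories eventually has a head-on collision, then the steady state is
unique, the current satisfies a full large deviation principle, and the Gallavotti-Cohen relation
holds for fluctuations of every size, in discrete and in continuous time. Otherwise the relation
fails in every steady state. Both cases occur. For discs of radius $R$ on the square lattice and
$1\le |E|<1/R$, the first holds for all directions of $E$ outside a set of measure $O(\sqrt{R|E|})$,
and the second holds for fields nearly parallel to an axis. The second case also occurs with finite
horizon and arbitrarily many steady states, so hyperbolicity does not imply ergodicity in this model.
\end{abstract}

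\maketitle

\section{Introduction}\label{sec:intro}

A charged particle moving among periodic convex scatterers, pushed by a constant field and held at
unit speed by a Gaussian thermostat, is one of the simplest mechanical models of electrical
conduction \cite{MH}. For a weak field and finite horizon, Chernov, Eyink, Lebowitz and Sinai
\cite{CELS} constructed its unique steady state and derived Ohm's law. Chernov \cite{Ch} treated
general small forces, and Chernov and Dolgopyat \cite{CD} treated weak fields in infinite horizon.

The fluctuation theorem of Gallavotti and Cohen \cite{GC}, prompted by the simulations in \cite{ECM},
says that in a steady state an average entropy production $z$ over a long time $t$ is about $e^{zt}$
times more likely than $-z$; see \cite{CJPS} for a recent account. It was proved for reversible
transitive Anosov systems, and the chaotic hypothesis of \cite{GC} proposes that chaotic particle
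systems behave in the same way. Demers, Rey-Bellet and Zhang \cite{DRZ} confirmed this for the finite
horizon Lorentz gas under small forces. Their proof perturbs the transfer operator of the unforced
billiard, and the admissible force depends on the range of fluctuations considered.

The main interest of the fluctuation theorem, however, is that it should hold far from equilibrium.
For smooth thermostats on negatively curved surfaces, transitivity and positive entropy production
are known at strong fields \cite{W1,DP}. For the Lorentz gas, Wojtkowski \cite{W1,W2} proved uniform
hyperbolicity whenever the field is smaller than the curvature of the scatterers, and showed that
elliptic orbits can appear beyond this bound. Bonetto, Daems and Lebowitz \cite{BDL} suggested that
the results of \cite{CELS} might therefore extend to larger fields, and the survey
\cite[Section 3.3.3]{De} regards Wojtkowski's condition, with bounded flights, as sufficient for
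ergodicity. The difficulty is that the irreducibility used in the theory of dispersing billiards (see
\cite{CM,DL}) comes from a mixing smooth invariant measure, either of the system or of a nearby one.
At a strong field no such measure is available.

We determine when the fluctuation theorem holds in Wojtkowski's range. It holds if and only if every
diverging beam eventually contains a ray that hits a scatterer perpendicularly. In that case the
steady state is unique, and the symmetry is valid for the vector current and for all fluctuations. We
verify the criterion at strong fields for dilute lattices. We also show that it can fail: a beam can
be trapped forever in glancing collisions along a row of scatterers. This gives reversible, uniformly
hyperbolic Lorentz gases with many steady states, none of which satisfies the fluctuation relation.

It is well known that the relation is in doubt when an attractor separates from its time reverse
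\cite{BG}, and such a separation has been seen numerically beyond the hyperbolic range \cite{DM}. Our
starting point is that head-on collisions are the fixed points of time reversal, so an unstable
manifold through one crosses its own reverse. Sinai's version of the Hopf argument \cite{Si} turns
such crossings into irreducibility; the use of crossings to identify SRB measures follows
\cite{RRTU}. For the large deviations we obtain the variational rate function familiar from smooth
dynamics \cite{Ki,Y}, by approximating ergodic measures in the spirit of Katok \cite{Ka}. The main
step there is a convexity argument showing that any two nearby orbits which separate in both time
directions span a large rectangle of regular orbits, however closely they pass to tangencies.

Section~\ref{sec:fluct} recalls the two fluctuation relations, and Section~\ref{sec:results} gives
the model and the results. Section~\ref{sec:frame} sets out the hyperbolic estimates, which are
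proved in Appendix~\ref{app}. Section~\ref{sec:steady} treats the steady states and the role of
head-on collisions, Section~\ref{sec:ldp} the large deviations, and Section~\ref{sec:examples} the
examples.

\subsection{Transient and steady state fluctuation relations}\label{sec:fluct}

Let $T$ be an invertible map, nonsingular for a probability measure $\mu_0$. Let $\iota$ be an
involution that preserves $\mu_0$ and satisfies $\iota T\iota=T^{-1}$. The entropy production is
$s=-\log J_{\mu_0}T$, and $S_n$ denotes Birkhoff sums. The map $\iota T^n$ is an involution with
Jacobian $e^{-S_ns}$, so for bounded $F$,
\begin{equation}\label{eq:transient}
\mu_0(F\circ\iota T^n)=\mu_0(Fe^{-S_ns}).
\end{equation}
This is the transient relation of Evans and Searles \cite{ES}. Put
\[
e_\mu(a)=\lim_{n\to\infty}\frac1n\log\mu(e^{-aS_ns})
\]
when the limit exists. Then \eqref{eq:transient} gives $e_{\mu_0}(a)=e_{\mu_0}(1-a)$. The
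Gallavotti-Cohen relation is the same symmetry for a steady state $\mu$. Its first consequence is
$e_\mu(1)=0$. Since $e^{-S_ns}\circ\iota$ is the density of $T^n_*\mu_0$, the number $\mu(e^{-S_ns})$
measures how much of the evolved density lies on the reversed state $\iota_*\mu$. We shall see that
this one quantity decides whether the whole relation holds.

\section{The Model and the Main Results}\label{sec:results}

Let $\bL\subset\R^2$ be a lattice. The scatterers form a locally finite, $\bL$-periodic family of
pairwise disjoint compact convex sets, with $C^3$ boundaries of curvature $\cK>0$. Fix $E\ne0$. The
particle is reflected elastically at the scatterers, and between collisions it obeys
\begin{equation}\label{eq:flow}
\dot q=v,\qquad \dot v=E-(E\cdot v)v,\qquad |v|=1 .
\end{equation}
We write $q^\parallel,q^\perp$ for the components of $q$ along and across $E$, and $\theta$ for the
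angle from $E$ to $v$. Then $\dot\theta=-|E|\sin\theta$.

A collision is a pair $x=(r,\vf)$. Here $r$ is arclength on the scatterer, and
$\vf\in[-\pi/2,\pi/2]$ is the angle from its outward normal $\mathbf n$ to the outgoing velocity,
both measured counterclockwise. Let $\widetilde M$ be the space of collisions in the plane,
$M=\widetilde M/\bL$, and $T$ the collision map. The time reversal is $\iota(r,\vf)=(r,-\vf)$, and
$\mu_0$ is the normalization of $\cos\vf\,dr\,d\vf$ on $M$. Let $\Delta(x)\in\R^2$ and $\tau(x)$ be
the displacement and the duration of the flight from $x$. As recalled in Section~\ref{sec:flat},
$s=E\cdot\Delta$.

The \emph{basin} of a measure $\mu$ is the set of $x$ with $\frac1n\sum_{k<n}\delta_{T^kx}\to\mu$
weakly. A \emph{steady state} is an ergodic invariant probability measure whose basin has positive
$\mu_0$-measure.

\subsection{Assumptions}

We make two standing assumptions.

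\medskip
\noindent\textbf{(A1)} (\textbf{Wojtkowski's condition}) \emph{$\kappa:=\cK+E\cdot\mathbf n>0$ on the
boundary of each scatterer.}

\smallskip
\noindent\textbf{(A2)} (\textbf{No runaway}) \emph{Every line parallel to $E$ meets the interior of a
scatterer.}

\medskip
For discs of radius $R$, (A1) says $R|E|<1$. Assumption (A2) is weaker than finite horizon, which
requires the same of all lines.

A \emph{beam} is an open arc $\vf=\vf(r)$ in $M$ whose slope is positive and Lipschitz. It represents
a diverging family of trajectories. A collision is \emph{head-on} if $\vf=0$. The following condition
may or may not hold.

\medskip
\noindent\textbf{(H)} (\textbf{Head-on collisions}) \emph{Every beam contains a point whose forward
orbit has a head-on collision, with no tangential collision before it.}

\subsection{Statement of results}

\begin{theorem}[Steady states]\label{thm:steady}
Assume {\rm(A1)} and {\rm(A2)}. There are finitely many steady states, and their basins cover
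$\mu_0$-almost all of $M$. Each steady state $\mu$ is an SRB measure and has $\mu(s)>0$.
\end{theorem}

Our main result is the following. A large deviation principle is called \emph{full} if its bounds
hold for all open and all closed sets.

\begin{theorem}[Dichotomy for the fluctuation relation]\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{enumerate}
\item[(I)] Suppose {\rm(H)} holds. Then there is exactly one steady state $\mu$, and its support is
$M$. Under $\mu$ and under $\mu_0$, the averages $\frac1n(S_n\Delta,S_n\tau)$ satisfy a full large
deviation principle with the same convex rate function $I$, and
\begin{equation}\label{eq:GC}
I(-z,u)=I(z,u)+E\cdot z\qquad\text{for all }(z,u)\in\R^2\times\R .
\end{equation}
In particular $e_\mu(a)$ exists and equals $e_\mu(1-a)$ for every $a\in\R$. Under the flow-invariant
measure associated with $\mu$, the current $(q(t)-q(0))/t$ satisfies a full large deviation principle
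whose rate function obeys $\hat I(-j)=\hat I(j)+E\cdot j$ for all $j\in\R^2$.
\item[(II)] Suppose {\rm(H)} fails. Then there are $C,c>0$ such that $\mu(e^{-S_ns})\le Ce^{-cn}$ for
every steady state $\mu$ and every $n$.
\end{enumerate}
\end{theorem}

To compare the two cases, consider
\[
\frac1n\log\frac{\mu(|S_ns/n-z|<\delta)}{\mu(|S_ns/n+z|<\delta)}
\]
and let $n\to\infty$, then $\delta\to0$. In case (I) the upper and lower limits equal $z$ wherever
the rate function of $S_ns/n$ is finite, which includes $|z|\le\mu(s)$. In case (II), Markov's
inequality shows that they are at least $z+c$ at $z=\mu(s)$. So the relation then fails already at
the typical value.

The next two theorems show that both cases occur, on the same table and at the same field strength.

\begin{theorem}[Validity at strong fields]\label{thm:strong}
There is an absolute constant $C$ with the following property. Let the scatterers be the discs of
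radius $R<1/2$ centered on $\Z^2$, and fix a field strength $1\le|E|<1/R$. Then {\rm(A1)}, {\rm(A2)}
and {\rm(H)} hold for all directions of $E$ outside a set of measure at most $C\sqrt{R|E|}$.
\end{theorem}

Thus for most directions the fluctuation theorem holds up to a fixed fraction of Wojtkowski's bound.
These fields turn the velocity in a time of order $1/|E|\le1$, while the unforced mean free path is
of order $1/R$. So for small $R$ the collision map is not close to that of the unforced billiard.

\begin{theorem}[Failure in the hyperbolic range]\label{thm:fail}
Fix $R<1/2$ and a field strength $0<|E|<1/R$.
\begin{enumerate}
\item On the table of Theorem~\ref{thm:strong}, let $E$ make a sufficiently small nonzero angle with
a coordinate axis. Then {\rm(A1)} and {\rm(A2)} hold, {\rm(H)} fails, and there is a steady state in
which $E\cdot v\ge|E|/2$ at all times.
\item For every $p$ there are a finite horizon table of discs of radii at most $R$ and a direction of
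$E$ for which there are at least $p$ such steady states.
\end{enumerate}
\end{theorem}

\begin{remark}
On a fixed finite horizon table, \cite{DRZ} gives $e_\mu(1)=0$ for small $E$, so {\rm(H)} holds there
by {\rm(II)}. Unlike \cite{DRZ}, we do not obtain analyticity of $e_\mu$. We also leave open whether
{\rm(H)} holds in the whole range $R|E|<1$ for the dense triangular table of \cite{MH}.
\end{remark}

\section{Hyperbolic Framework}\label{sec:frame}

From now on $C$ denotes constants depending on the table and on $E$, and $\asymp$ means equality up to
such constants.

\subsection{Flat coordinates}\label{sec:flat}

Following \cite{W1,W2}, put $w=|E|^{-1}\exp(|E|(q^\parallel+iq^\perp))$. This map is conformal, with
$|dw|=e^{E\cdot q}|dq|$. It sends each flight to a straight segment with direction
$\alpha=\theta+|E|q^\perp$. It sends the boundary of each scatterer to a curve of curvature
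$e^{-E\cdot q}\kappa>0$ and total turning $2\pi$, hence to a convex curve. So the system is locally a
dispersing billiard. In particular $T$ preserves $e^{E\cdot q}\cos\vf\,dr\,d\vf$ on $\widetilde M$,
which gives $s=E\cdot\Delta$. Also, no flight returns to the scatterer it left, so $\tau$ is bounded
below.

By (A2) and compactness, every long enough segment parallel to $E$ enters some scatterer to a definite
depth. A free trajectory spends a bounded time with $\theta$ outside any given neighborhood of
$\{0,\pi\}$. Hence flights have bounded length, even when continued through tangencies.

Let $\psi$ be the direction of the normal in the $w$-plane, so that $d\psi=\kappa\,dr$. Then
$\alpha^\pm=\psi\pm\vf$ are the outgoing direction and the reversed incoming direction. They are
local coordinates on $M$, defined up to constants and exchanged by $\iota$. We use the metric $d$
given by $\max\{|d\alpha^+|,|d\alpha^-|\}$.

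Along an orbit $(x_k)$ in $\widetilde M$, describe a tangent vector by $a_k=(-1)^kd\alpha^+(x_k)$, so
that $d\alpha^-(x_k)=(-1)^{k-1}a_{k-1}$. Let $\ell_k\asymp e^{E\cdot q_k}$ be the length of the $k$th
flight in the $w$-plane, and let $\rho_k=e^{E\cdot q_k}\cos\vf_k/(2\kappa_k)$. At distance $t$ along
that flight, the ray is displaced to the left by $(-1)^ky_k(t)$, where
\begin{equation}\label{eq:y}
y_k(t)=\rho_k(a_k-a_{k-1})+ta_k .
\end{equation}
The derivative of $T$ is given by $y_{k+1}(0)=y_k(\ell_k)$, that is,
\begin{equation}\label{eq:jacobi}
\rho_{k+1}(a_{k+1}-a_k)=\rho_k(a_k-a_{k-1})+\ell_ka_k .
\end{equation}
For the ratios $\zeta_k=a_{k-1}/a_k$ this reads
\begin{equation}\label{eq:slope}
\zeta_{k+1}=\frac{\rho_{k+1}}{\rho_{k+1}+\ell_k+\rho_k(1-\zeta_k)} .
\end{equation}
Put $\lambda=\sup\rho_{k+1}/(\rho_{k+1}+\ell_k)<1$. If $\zeta_k\le1$, then
$\zeta_{k+1}\in[0,\lambda]$. If $\zeta_k\in[0,\lambda]$, then moreover
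\begin{equation}\label{eq:contract}
C_1^{-1}\cos\vf_{k+1}\le\zeta_{k+1}\le\bar\zeta(x_{k+1}),\qquad
0\le\frac{\partial\log(1-\zeta_{k+1})}{\partial\log(1-\zeta_k)}\le\lambda ,
\end{equation}
where $\bar\zeta=\min\{\lambda,C_1\cos\vf\}$ for a suitable constant $C_1$.

An open arc $W$ is \emph{unstable} if $\zeta\in[0,\lambda]$ along it, and \emph{stable} if $\iota W$
is unstable. We write $m_W$ for its length measure and $|W|$ for its length. On an unstable curve
$dm_W=|d\alpha^+|\le2|d\vf|$, so $|W|\le2\pi$. The expansion along it is
$J_WT^n=\prod_{k=1}^n\zeta_k^{-1}\ge\lambda^{-n}$. Beams have $|\zeta|<1$, and horizontal lines have
$\zeta=-1$, so the images of both are unstable.

Let $\cS_0=\{\cos\vf=0\}$ and $\cS_{\pm n}=\bigcup_{k=0}^nT^{\mp k}\cS_0$. Then
$T^n:M\setminus\cS_n\to M\setminus\cS_{-n}$ is a diffeomorphism, and orbits avoiding $\cS_0$ are
called \emph{regular}. As for any dispersing billiard with bounded flights, $\cS_n$ consists of
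$\cS_0$ and the closures of finitely many stable curves. Each statement below has a time reverse,
which we use freely.

We need one more identity. For two solutions $a,b$ of \eqref{eq:jacobi}, the quantity
$\rho_k(a_kb_{k-1}-a_{k-1}b_k)$ does not depend on $k$. Take $a$ tangent to an unstable curve $W$ at
$x_0$, and $b$ tangent to the stable line $V=\{\alpha^+=\text{const}\}$ at $x_n$. Comparing $k=1$ with
$k=n$, and using $\rho_1|a_1|\asymp\ell_0|a_0|$, we get
\begin{equation}\label{eq:dual}
\frac{e^{-S_ns(x_0)}}{J_WT^n(x_0)}\asymp\frac{\cos\vf_n}{J_VT^{-(n-1)}(x_n)}
\le C\prod_{k=1}^n\bar\zeta(x_k).
\end{equation}

\subsection{Nearby orbits}

The \emph{clearance} $\cl(x)$ is the smaller of $\cos\vf(x)$ and the distance from the flight of $x$
to the scatterers other than the two it joins. We set $\cl=0$ on $\cS_1$. In the next lemma a flight
may be a limit of regular flights. For two nearby orbits we use $a_k$ also for the finite difference
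$(-1)^k(\alpha^+(x_k')-\alpha^+(x_k))$, so that $d(x_k,x_k')=\max\{|a_{k-1}|,|a_k|\}$.

\begin{lemma}\label{lem:near}
\begin{enumerate}
\item[(a)] If $T$ is smooth on an unstable curve, and $x$ is a point of it at distance at least $\eta$
from its ends, then $\cl(x)\ge\eta/C$.
\item[(b)] Let $(x_0,x_1)$ and $(x_0',x_1')$ be flights with $\cos\vf_1\ge\delta$ and
$d(x_0,x_0')\le\delta^2/C$. If $\cos\vf_1'\ge\delta$ or $\cl(x_0)\ge\delta$, then
$d(x_1,x_1')\le Cd(x_0,x_0')/\delta$.
\item[(c)] There are $\delta_1>0$ and $\lambda_1<1$ with the following property. Within distance
$\delta_1$ of a flight $(x_k,x_{k+1})$, and ignoring other scatterers, flights are described by an
equation $a_k=\Phi_k(a_{k-1},a_{k+1})$. Here $\Phi_k$ is $C^1$, vanishes at the origin, and is
$\lambda_1$-Lipschitz for the maximum norm.
\end{enumerate}
\end{lemma}

By (c), two orbits that are $\delta_1$-close for $0\le k\le n$ satisfy
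\begin{equation}\label{eq:max}
|a_k|\le\max\{\lambda_1^{k+1}|a_{-1}|,\ \lambda_1^{n-k}|a_n|\},\qquad -1\le k\le n .
\end{equation}

\subsection{Growth of curves and invariant manifolds}

This subsection adapts the standard theory of \cite[Chapter 5]{CM} and \cite{Ch}. Let $\cW^u$ be the
set of unstable curves along which $\log(1-\zeta)$ is Lipschitz with a fixed large constant, and let
$\cW^s=\iota\cW^u$. Cut $M$ into homogeneity strips along the lines $|\vf|=\pi/2-k^{-2}$, $k\ge k_0$.
A curve is \emph{homogeneous} if it lies in one strip.

\begin{lemma}\label{lem:onestep}
The smooth pieces of the image of a curve in $\cW^u$ belong to $\cW^u$. Every beam or horizontal
segment has an image containing a curve of $\cW^u$. One can choose $k_0$, $\delta_0>0$ and
$\vartheta<1$ so that, for $W\in\cW^u$ with $|W|\le\delta_0$, the homogeneous components $W'$ of $TW$
satisfy
\begin{equation}\label{eq:onestep}
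\sum_{W'}\sup_{W'}\bar\zeta^{\,2/3}\le\vartheta .
\end{equation}
If $W\in\cW^u$ and $TW,\dots,T^nW$ are homogeneous curves, then $\log J_WT^n$ and $S_ns$ are uniformly
$1/3$-H\"older as functions on $T^nW$.
\end{lemma}

Call $W\in\cW^u$ \emph{admissible} if it is homogeneous and $|W|\le\delta_0$, and \emph{long} if also
$|W|\ge\delta_0/3$. Let $\cG_1(W)$ consist of the homogeneous components of $TW$, where those longer
than $\delta_0$ are cut into pieces of length between $\delta_0/2$ and $\delta_0$. Define the
generations $\cG_n(W)$ by iterating this rule. For $a\in\{0,1\}$ put
\[
Y_n^a(W)=\sum_{W'\in\cG_n(W)}\ \sup_{T^{-n}W'}\frac{e^{-aS_ns}}{J_WT^n} .
\]

\begin{lemma}\label{lem:growth}
Let $W$ be admissible and $a\in\{0,1\}$. The curves with no long ancestor in generations
$1,\dots,n-1$ contribute at most $C\vartheta^n$ to $Y_n^a(W)$. Moreover
\begin{equation}\label{eq:growth}
Y_n^a(W)\le C\vartheta^n+C\sum_{k=1}^n\vartheta^{n-k}\int_We^{-aS_ks}\,dm_W .
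\end{equation}
In particular $Y_n^0(W)\le C(\vartheta^n+|W|)$.
\end{lemma}

Call $x$ \emph{tempered} if $\inf_{n\ge0}(n+1)^2\cl(T^nx)>0$. Its \emph{stable manifold} $W^s(x)$ is
the maximal curve of $\cW^s$ through $x$ whose forward images are all stable curves disjoint from
$\cS_1$. Let $r^s(x)$ be the distance from $x$ to its ends. Define $W^u$ and $r^u$ by time reversal.

\begin{lemma}\label{lem:manifolds}
Every tempered point has a stable manifold, which consists of tempered points. For admissible $W$ and
all $n\ge0$, $\ve>0$,
\begin{equation}\label{eq:tails}
m_W\{\cl\circ T^n<\ve\}\le C\ve,\qquad m_W\{r^s\circ T^n<\ve\}\le C\ve .
\end{equation}
Holonomy along stable manifolds between curves of $\cW^u$ preserves null sets. The conditional
measures of $\mu_0$ on stable manifolds are equivalent to length.
\end{lemma}

We refer to the last two assertions as \emph{absolute continuity}.

\section{Proof of Theorem~\ref{thm:steady} and of Theorem~\ref{thm:main}(II)}\label{sec:steady}

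\subsection{Construction of the steady states}

Call a probability measure \emph{standard} if it has the form $\int\mu_W\,\cP(dW)$, where $W$ is
admissible, $d\mu_W/dm_W\asymp|W|^{-1}$, and $\int|W|^{-1}\,d\cP<\infty$. The measure $\mu_0$ is
standard, as one sees from the lines $\alpha^-=\text{const}$. The following argument is classical;
compare \cite{Ch}.

\begin{proposition}\label{prop:srb}
There are finitely many steady states $\mu_1,\dots,\mu_p$. Each is standard, with curves contained in
unstable manifolds. Their basins $B_1,\dots,B_p$ cover almost every point of every curve in $\cW^u$.
\end{proposition}

\begin{proof}
Let $U$ be admissible, and let $\mu$ be a limit point of the Ces\`aro averages of $T^n_*m_U/|U|$. By
Lemmas~\ref{lem:onestep} and~\ref{lem:growth} and the Arzel\`a-Ascoli theorem, $\mu$ is standard with
$\int|W|^{-1}d\cP\le C$. Thus $\mu(\cS_1)=0$, so $\mu$ is invariant. By \eqref{eq:tails} and
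invariance, almost every point is tempered in both time directions.

Almost every curve $W$ of $\mu$ contains such a point and is a limit of curves
$W_l\in\cG_{n_l}(U)$ with $n_l\to\infty$. For fixed $k$, homogeneity then keeps $T^{-k}W_l$ away from
$\cS_0$. So these curves converge to an unstable curve, on which $T^k$ is smooth by
Lemma~\ref{lem:near}(a). Hence $W$ lies in an unstable manifold. Backward averages are constant on
$W$, so by Birkhoff's theorem almost all of $W$ lies in the basin of a single ergodic component of
$\mu$.

From \eqref{eq:tails} we have the following property.
\begin{itemize}
\item[$(*)$] If two admissible curves of length at least $\eta$ are close enough, depending only on
$\eta$, then at least half of each is joined to the other by stable manifolds.
\end{itemize}
Basins are saturated by stable manifolds. So by $(*)$, absolute continuity and compactness, only
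finitely many basins occur on curves of length at least $\eta$, over all choices of $U$ and $\mu$.
Each of these basins has positive area, by $(*)$ applied to translates of a curve. In particular
$\mu$ has countably many ergodic components, and each is standard. Applying Lemma~\ref{lem:growth} to
a high iterate of a component shows that its basin occurs on a curve of length at least $1/C$. Hence
there are finitely many components $\mu_1,\dots,\mu_p$ altogether.

Finally, by $(*)$, a fraction at least $1/C$ of the mass of some $T^n_*m_U$ lies in $\bigcup B_i$.
Since basins are invariant, $m_U(\bigcup B_i)\ge|U|/C$ for every admissible $U$. The Lebesgue density
theorem gives the last assertion, which also shows that there are no other steady states.
\end{proof}

\subsection{Head-on collisions and irreducibility}

For an unstable curve $U$ and a stable curve $V$, write $U\to V$ if a regular orbit segment leads
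from $U$ to $V$. Write $i\sim j$ if $W^u(y)$ meets $\iota W^u(y')$ for a set of pairs $(y,y')$ of
positive $\mu_i\times\mu_j$-measure. This relation is symmetric.

\begin{lemma}\label{lem:incl}
Suppose a stable curve $V$ meets $W^u(y)$ for a set of $y$ of positive $\mu_i$-measure. Then $U\to V$
for every $U\in\cW^u$ with $m_U(B_i)>0$.
\end{lemma}

\begin{proof}
We may take $U$ admissible. Let $A$ be the closure of the set of points that lie on a curve of some
$\cG_n(U)$ at distance at least $\eta$ from its ends. By Lemma~\ref{lem:growth},
$T^n_*m_U(M\setminus A)\le C\eta$. The Ces\`aro averages of $T^n_*(m_U|_{B_i})$ converge to
$m_U(B_i)\mu_i$, so $\mu_i(A)>0$ for small $\eta$.

By ergodicity there is $y$ such that $W^u(y)$ meets $V$ at a point $z$, and $T^{-k}y\in A$ for
infinitely many $k\ge0$. Since $z$ is tempered in backward time, the smooth piece of $T^{-k}V$
through $T^{-k}z$ extends a distance at least $c(z)k^{-2}$ on both sides. Also
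$d(T^{-k}y,T^{-k}z)\le C\lambda^k$. So for a large such $k$, an image of $U$ crosses this piece.
\end{proof}

\begin{lemma}\label{lem:hopf}
Let $B$ be an invariant set that agrees, modulo $\mu_0$-null sets, both with a union of stable
manifolds and with a union of unstable manifolds. Then $\mu_0(B)\in\{0,1\}$.
\end{lemma}

\begin{proof}
Let $x$ lie on no $\cS_{-n}$, and center the coordinates $(\alpha^+,\alpha^-)$ at $x$. Put
\[
\Sigma=\{|\alpha^-|\le\alpha^+\}\setminus\{x\},\qquad D=[-\ve,\ve]^2,\qquad
D'=D+\Big(\frac{10\ve}{1-\lambda},0\Big).
\]
There is $A=A(\lambda)$ such that a stable curve through a point of $D'$, if it extends far enough,
leaves $\Sigma$ on both sides within distance $A\ve$. We can choose $A$ so that this curve then
crosses every unstable curve extending $A\ve$ on both sides of a point of $D$.

Fix $N$ and let $\ve$ be small. Near $x$ the set $\cS_{-N}$ is absent, and $\cS_N$ consists of
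finitely many stable curves issuing from $x$, which miss $\Sigma$. By \eqref{eq:tails}, all but a
fraction $CA\lambda^N$ of the points $z\in D'$ have $r^s(T^Nz)\ge A\lambda^N\ve$. The preimage of
$W^s(T^Nz)$ can be cut only at $\cS_N$, so for these points $W^s(z)$ traverses $\Sigma$. In the same
way, all but a fraction $CA\lambda^N$ of the points $y\in D$ have $r^u(y)\ge A\ve$. For such $y$ and
$z$, the curves $W^u(y)$ and $W^s(z)$ meet. By absolute continuity, $1_B(y)=1_B(z)$ for almost all
such pairs.

So the density of $B$ in $D$ is within $CA\lambda^N$ of $0$ or $1$ for all small $\ve$. It is
continuous in $\ve$ and $N$ is arbitrary, so $B$ has density $0$ or $1$ at $x$. By time reversal the
same holds if $x$ lies on no $\cS_n$. The remaining points of $M\setminus\cS_0$ form a countable set,
by transversality. A planar set whose essential boundary has zero length has zero perimeter
\cite[4.5.6, 4.5.11]{Fe}. Hence $1_B$ is almost everywhere constant on each component of $M$, that
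is, on each scatterer.

By invariance, scatterers joined by a flight carry the same constant. Assign to a phase point $(q,v)$
outside the scatterers the constant of the first scatterer it touches. A nearby trajectory first
touches one of the scatterers met by the given one up to its first nontangential collision. So the
assignment is locally constant. Since the complement of the scatterers is connected, it is constant.
\end{proof}

\begin{proposition}\label{prop:irred}
The following are equivalent:
\begin{enumerate}
\item[(i)] condition {\rm(H)};
\item[(ii)] $i\sim j$ for some $i,j$;
\item[(iii)] $U\to V$ for all $U\in\cW^u$ and $V\in\cW^s$.
\end{enumerate}
They imply that $p=1$ and that $\mu_1$ has full support.
\end{proposition}

\begin{proof}
Assume (i). The curves of $\mu_1$ are beams. So, by invariance, $W^u(y)$ crosses $\{\vf=0\}$ for a set
of $y$ of positive $\mu_1$-measure. Pass to a subset of positive measure on which the crossing point
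is at distance at least $\eta$ from the ends of $W^u(y)$ and lies in a fixed interval much shorter
than $\eta$. Since $\iota$ fixes $\{\vf=0\}$ pointwise, $W^u(y)$ meets $\iota W^u(y')$ for all $y,y'$
in this subset. Thus $1\sim1$.

Assume (ii). We first claim that
\begin{equation}\label{eq:UV}
U\to V\quad\text{whenever } m_U(B_i)>0\text{ and }m_V(\iota B_j)>0 .
\end{equation}
By Lemma~\ref{lem:incl}, $U\to\iota W^u(y')$ for a set of $y'$ of positive $\mu_j$-measure. The images
of $U$ have countably many smooth pieces, so one piece $U'$ meets $\iota W^u(y')$ for a set of $y'$ of
positive measure. The time reverse of Lemma~\ref{lem:incl} gives $U'\to V$, proving \eqref{eq:UV}.

Suppose that $D=\iota B_j\setminus B_i$ has positive area, and take $U$ almost entirely contained in
$B_i$. By absolute continuity, \eqref{eq:UV} applies to $V=W^s(x)$ for almost every $x\in D$. So one
piece $U'$ of an image of $U$ meets $W^s(x)$ for a set of $x\in D$ of positive area. The intersection
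points lie outside $B_i$ and have positive length in $U'$, a contradiction. Thus
$\iota B_j\subset B_i$ modulo null sets. By symmetry $\iota B_i\subset B_j$, so $B_i=\iota B_j$ modulo
null sets. Lemma~\ref{lem:hopf} gives $\mu_0(B_i)=1$. Hence $p=1$, and (iii) follows from
\eqref{eq:UV} and Proposition~\ref{prop:srb}.

Assume (iii). By Lemma~\ref{lem:onestep} we may take $U$ in an image of a given beam and $V$ in a
preimage of $\{\vf=0\}$. This gives (i). Taking for $U$ the curves of $\mu_1$, and $V$ inside a given
open set, shows that this set has positive $\mu_1$-measure.
\end{proof}

\subsection{Overlap with the reversed steady states}

For admissible $W$ put
\[
\nu_{n,W}=T^n_*(e^{-S_ns}m_W),\qquad N_n(W)=\int_We^{-S_ns}\,dm_W .
\]

\begin{lemma}\label{lem:overlap}
For every coordinate rectangle $D\subset M$ and $n\ge1$,
\begin{equation}\label{eq:overlap}
\nu_{n,W}(D)\le C(\mu_0(D)+\vartheta^n).
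\end{equation}
Moreover $Y_n^1(W)\le C$, and $N_n(W)\le C|W|^\gamma$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Parametrize $T^nW$ by $\alpha^+$. Then $\nu_{n,W}(D)$ is the integral over $b$ of the sum of the
weights $e^{-S_ns}/J_WT^n$ over the points of $T^nW\cap D\cap\{\alpha^+=b\}$. Cut
$D\cap\{\alpha^+=b\}$ into admissible stable curves $V$. Each curve in the $(n-1)$th backward
generation of $V$ meets $TW$ in a bounded number of points. So by \eqref{eq:dual} and
Lemma~\ref{lem:growth}, the sum is at most
\[
C\sum_V\Big(\sup_V\cos\vf\Big)\,Y^0_{n-1}(\iota V)
\le C\sum_V\Big(\sup_V\cos\vf\Big)(\vartheta^n+|V|).
\]
We have $\sum_V\sup_V\cos\vf\le C$, and $\cos\vf$ varies by a bounded factor on each $V$. Integrating
over $b$ gives \eqref{eq:overlap}. Hence $N_n\le C$, and $Y_n^1\le C$ by \eqref{eq:growth}.

Now split $N_n(W)$ according to the first generation $k\ge1$ in which the orbit lies on a long curve,
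putting $k=n$ if there is none. By Lemma~\ref{lem:growth} and the bound $N_{n-k}\le C$, the $k$th part
is at most $C\vartheta^k$. By bounded distortion on long curves, it is also at most
$CN_k(W)\le Ce^{k\|s\|_\infty}|W|$. Summing the smaller of these two bounds over $k$ gives
$C|W|^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(II)}]
Fix $\mu=\mu_i$. For rational $\eta>0$ let $A_\eta$ be the support of the restriction of $\mu$ to
$\{r^u\ge\eta\}$. A stable manifold through a point of $A_\eta$ meets $W^u(y)$ for a set of $y$ of
positive $\mu$-measure. Since (H) fails, Proposition~\ref{prop:irred} gives
$\iota_*\mu_j(A_\eta)=0$ for all $j$. The backward averages of $\mu_0$-almost every point converge to
some $\iota_*\mu_j$, and $A_\eta$ is closed. Therefore
\begin{equation}\label{eq:null}
\inf_{k\ge0}\mu_0(T^kA_\eta)=0 .
\end{equation}

Let $\cU$ be the set of admissible pieces $W$ of unstable manifolds such that, for $m_W$-almost every
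$x$ and all $n$ and $\eta$, the inequality $r^u(T^nx)\ge\eta$ implies $T^nx\in A_\eta$. Almost every
curve of $\mu$ belongs to $\cU$, and $\cG_n(W)\subset\cU$ for $W\in\cU$.

Let $W\in\cU$. In $N_{n+k}(W)$, the points whose $n$th image is within $\eta$ of an end of its curve in
$\cG_n(W)$ contribute at most $CY_n^1(W)\eta^\gamma$, by Lemma~\ref{lem:overlap}. Hence
\[
N_{n+k}(W)\le C\eta^\gamma+\nu_{n,W}(1_{A_\eta}e^{-S_ks}).
\]
By \eqref{eq:overlap}, every limit point of measures $\nu_{n,W_n}$ as $n\to\infty$ is at most $C\mu_0$.
The function $1_{A_\eta}e^{-S_ks}$ is bounded, and upper semicontinuous outside the closed null set
$\cS_k$. Its $\mu_0$-integral is $\mu_0(T^kA_\eta)$. So
\[
\limsup_{n\to\infty}\ \sup_{\cU}N_n\le C\eta^\gamma+C\mu_0(T^kA_\eta),
\]
with $C$ independent of $k$ and $\eta$. By \eqref{eq:null} the left side is zero. Then
\eqref{eq:growth} gives $\sup_\cU Y_n^1\to0$. This sequence is submultiplicative, so it decays
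exponentially. Since $\mu$ is standard, $\mu(e^{-S_ns})\le C\sup_\cU Y_n^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steady}]
After Proposition~\ref{prop:srb}, it remains to show $\mu(s)>0$. If (H) fails, this follows from (II)
and Jensen's inequality.

Assume (H). Lemma~\ref{lem:overlap} gives $\mu(e^{-S_ns})\le C$. So $\mu(s)\ge0$, and the negative part
of $S_ns$ is bounded in $L^1(\mu)$. Suppose $\mu(s)=0$. Then $S_ns$ is bounded in $L^1(\mu)$. A cocycle
with tight sums is a coboundary \cite{Sc}, so $s=g\circ T-g$ with $g$ measurable. Thus
$F=E\cdot q-g$ is an invariant function on $\widetilde M$, defined almost everywhere for the lift of
$\mu$.

Take a compact set of $\mu$-measure greater than $1/2$ on which $g$ is continuous. Two typical points
visit it simultaneously infinitely often, in both time directions. If they lie on one stable or
unstable manifold, it follows that $F$ has the same value at both. So $F$ is constant almost
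everywhere on almost every curve of $\mu$, and by $(*)$ it takes only countably many values. Let $F_0$
be a value taken with positive measure.

The group $E\cdot\bL$ is nonzero and finitely generated, so it differs from $2E\cdot\bL$. Hence the
invariant set $\{F\in F_0+2E\cdot\bL\}$ shows that the lift of $\mu$ to $\widetilde M/2\bL$ is not
ergodic. But (H) does not depend on the choice of the period lattice. By Propositions~\ref{prop:srb}
and~\ref{prop:irred}, this lift is carried by the basin of the unique steady state on
$\widetilde M/2\bL$, and so it equals that steady state. This contradiction shows $\mu(s)>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(I)}\label{sec:ldp}

Assume (H). Uniqueness and full support were shown in Proposition~\ref{prop:irred}.

Let $X$ be the closure of the set of regular bi-infinite orbits $\bx=(x_k)$ in
$\widetilde M^{\Z}/\bL$, and let $\sigma$ be the shift. The space $X$ is compact, and $\sigma$ is
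expansive by \eqref{eq:max}. The function $f=(\Delta,\tau)$ is continuous on $X$. By
\eqref{eq:contract}, iterating \eqref{eq:slope} from the infinite past defines a continuous function
$\zeta:X\to[0,\lambda]$ with $\zeta\asymp\cos\vf_0$. For a $\sigma$-invariant probability measure
$\nu$, let $h(\nu)$ be its entropy and $\chi(\nu)=-\nu(\log\zeta)\in(0,\infty]$. Put
\begin{equation}\label{eq:rate}
P(\xi)=\sup_{\nu\text{ ergodic}}\{h(\nu)-\chi(\nu)+\xi\cdot\nu(f)\},\qquad
I(b)=\sup_{\xi\in\R^3}\{\xi\cdot b-P(\xi)\}.
\end{equation}
We shall show that $I$ is the rate function of $S_nf/n$ under every standard measure. The orbits in $X$
may touch scatterers tangentially, and the work lies in the lower bound.

\subsection{Connecting curves}

\begin{lemma}\label{lem:connect}
Let $U\in\cW^u$ and $V\in\cW^s$ have length at least $\delta$, where $\delta\le1/2$. There are
$k\le C|\log\delta|$ and an arc $U'\subset U$ on which $T^k$ is smooth and $J_UT^k\le\delta^{-C}$, such
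that $T^kU'$ meets $V$ at distance at least $\delta^C$ from the ends of $T^kU'$.
\end{lemma}

\begin{proof}
If $|U|\le\delta_0$, then $|U|\le\sum|W'|\sup_{W'}\bar\zeta$, where $W'$ runs over the homogeneous
components of $TU$. By \eqref{eq:onestep}, some $W'$ has
\[
|W'|/|U|\ge(\sup\nolimits_{W'}\bar\zeta)^{-1/3}\ge\lambda^{-1/3}.
\]
By \eqref{eq:contract}, $J_UT\le(|W'|/|U|)^C$ on $T^{-1}W'$. Iterating, in at most $C|\log\delta|$
steps we reach a curve $U_1$ of length $\delta_0$, with total expansion at most $\delta^{-C}$. In the
same way we find a stable curve $V_1\subset T^{-l}V$ of length $\delta_0$, with $l\le C|\log\delta|$
and $J_{V_1}T^l\ge\delta^C$.

By Proposition~\ref{prop:irred}, a regular orbit leads from $U_1$ to a point $z$ in the middle third of
$V_1$. Such a crossing persists for nearby curves, and the set of pairs $(U_1,V_1)$ is compact. So we
obtain an unstable arc of radius $1/C$ about $z$, after a bounded number of steps and with bounded
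expansion.

For $0\le j\le l$, the point $T^jz$ is at distance at least $\delta^C$ from the ends of $T^jV_1$. By
the time reverse of Lemma~\ref{lem:near}(a), the clearances of these $l$ flights and the cosines at
their endpoints are at least $\delta^C$. Also
$\prod_{j<l}C_1\cos\vf(T^jz)\ge J_{V_1}T^l(z)\ge\delta^C$. By Lemma~\ref{lem:near}(b), a subarc of
radius $\delta^{C'}$ about $z$, with $C'$ large, is mapped smoothly by $T^l$, with expansion at most
$\delta^{-C}$.
\end{proof}

\subsection{Boxes of regular orbits}

An \emph{$n$-box of size $\eta$} is a subset of $M\setminus\cS_n$ that is mapped diffeomorphically onto
a square of side $\eta$ by $(\alpha^+\circ T^n,\alpha^-)$.

\begin{lemma}\label{lem:box}
Let $\delta$ be small and $n\le1/\delta$. Let $\bx\in X$ satisfy $\cos\vf_k\ge\delta$ for
$0\le k\le n$. Assume one of the following:
\begin{enumerate}
\item[(i)] some $\bx'\in X$ has $d(x_k,x_k')\le\delta^{10}$ for $0\le k\le n$, and
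$|a_{-1}|,|a_n|\ge\delta^{12}$;
\item[(ii)] $\bx$ is periodic, and $n$ and $1/\delta$ are large depending on $\bx$.
\end{enumerate}
Then there is an $n$-box of size $\delta^{13}$ whose orbits stay within $\delta^{10}$ of $x_k$ for
$0\le k\le n$.
\end{lemma}

\begin{proof}
Prescribe $(a_n,a_{-1})=(u,v)$ with $|u|,|v|\le\delta^{10}$. By the contraction principle, the
equations of Lemma~\ref{lem:near}(c) for $0\le k<n$ have a unique solution with all
$|a_k|\le\delta^{10}$, and it is $C^1$ in $(u,v)$. This solution is a trajectory reflected by the same
scatterers as $\bx$, with $\cos\vf_k\ge\delta/2$. It may, however, run through other scatterers.

Number by $j=1,2,\dots$, in order of time, the occasions on which one of the $n$ flights of $\bx$ passes
within $\delta^9$ of another scatterer. Let $c_j(u,v)$ be the signed distance in the $w$-plane from the
perturbed flight to that scatterer. The solution is a regular orbit segment exactly when all $c_j>0$.
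By \eqref{eq:y},
\[
dc_j=\epsilon_j\,(y_j^+\,du-y_j^-\,dv).
\]
Here $\epsilon_j=\pm1$ is determined by the side on which the scatterer lies and by the parity of the
flight. The numbers $y_j^+>0$ and $-y_j^-<0$ are the values of \eqref{eq:y}, at the point of closest
approach, for the solutions of \eqref{eq:jacobi} with $(a_{-1},a_n)=(0,1)$ and $(1,0)$ respectively.

We use two properties of these numbers. First, $y_j^+$ is the product of $\rho_k(1-\zeta_k)+t$ and at
most $n$ ratios $\zeta_i$. As $(u,v)$ varies, the coefficients of \eqref{eq:slope} change by factors
$1+O(\delta^9)$, and by \eqref{eq:contract} so does each of these terms. Hence $y_j^+$, and likewise
$y_j^-$, is constant up to a factor $1+O(\delta^8)$. From now on $y_j^\pm$ denote the values at
$(0,0)$.

Second, $y_j^+/y_j^-$ increases by a factor at least $1+1/C$ from each $j$ to the next. Indeed, along
the trajectory the first solution has $\frac{d}{dt}\log y_k(t)\ge1/(C\ell_k)$, the second decreases in
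absolute value, and distinct scatterers are a definite distance apart.

Let $(u',v')$ be the boundary data of $\bx'$. In case (ii), take for $\bx'$ any regular orbit that is
$\delta^{10}$-close to $\bx$ on $[0,n]$. Put $A_j=y_j^+u'$, $B_j=y_j^-v'$ and $L_j=|A_j|+|B_j|$. By the
second property, there is a small constant $\beta>0$ such that
\begin{equation}\label{eq:exception}
|A_j-B_j|\ge4\beta L_j\qquad\text{for all $j$ with at most one exception.}
\end{equation}

In case (i), $c_j\ge0$ at both $(0,0)$ and $(u',v')$. By the first property, for $|t_1|,|t_2|\le1/2$,
\[
c_j\big((\tfrac12+t_1)u',(\tfrac12+t_2)v'\big)
\ge\tfrac12|A_j-B_j|+\epsilon_j(A_jt_1-B_jt_2)-C\delta^8L_j .
\]
Take $t_2=0$ and $t_1=\pm\beta$. If there is an exceptional index $j$, it has $|A_j|\ge L_j/3$, and we
choose the sign so that $\epsilon_jA_jt_1>0$. Then the right side is at least $\beta L_j/4$ for every
$j$. It stays positive when $t_1$ and $t_2$ vary by $\beta/8$. This gives the box.

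In case (ii), the occasions $j$ are exact tangencies, so $c_j(0,0)=0$, while $c_j(u',v')>0$. By
\eqref{eq:exception}, $\epsilon_j$ is the sign of $A_j-B_j$, with at most one exception. That sign
changes at most once. But $(\epsilon_j)$ is periodic, and $[0,n]$ contains many periods. So
$\epsilon_j$ is a constant $\epsilon$. Then all $c_j$ are positive on the quadrant $\epsilon u>0$,
$\epsilon v<0$, which again gives the box.
\end{proof}

\begin{lemma}\label{lem:many}
Let $\nu$ be ergodic with $\chi(\nu)<\infty$, and let $\ve>0$ be small. For arbitrarily large $n$ there
are $n'\in[(1-C\ve)n,n]$ and at least $e^{n(h(\nu)-C\ve)}$ disjoint $n'$-boxes of size $e^{-13\ve n}$
with the following properties. On each box $|S_{n'}f-n\nu(f)|\le C\ve n$, and $T^{n'}$ expands unstable
vectors by at most $e^{n(\chi(\nu)+C\ve)}$.
\end{lemma}

\begin{proof}
Put $\delta=e^{-\ve n}$. If $\nu$ is periodic, then $h(\nu)=0$ and Lemma~\ref{lem:box}(ii) provides one
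box. So let $\nu$ be nonatomic. There is a set $K$ of positive measure such that, for $\bx\in K$, all
large $n$ and all $-n\le i\le j\le n$:
\begin{itemize}
\item $\cos\vf_i\ge\delta$;
\item the sums of $f$ and $\log\zeta$ over $[i,j)$ are within $\ve n$ of their $\nu$-expectations;
\item the orbits that are $\delta_1$-close to $\bx$ on $[i,j]$ have measure at most
$e^{-(j-i)h(\nu)+\ve n}$.
\end{itemize}
The first two items follow from Birkhoff's theorem. The third follows from \eqref{eq:max} and the
Brin-Katok theorem \cite{BK}, which gives $h(\nu)$ as the decay rate of the measures of small Bowen
balls. We apply it at the first visit after time $i$ to a set on which its estimate is uniform; these
visits have gaps $o(n)$ in $[-n,n]$.

The set of orbits that stay $\delta_1$-close to a given one for all positive times is null. Otherwise,
by \eqref{eq:max}, its images would have fixed positive measure and diameters tending to zero, and
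$\nu$ would have an atom. The same holds for negative times. So for almost every $\bx\in K$ there are
$\bx'\in K$, arbitrarily close to $\bx$, for which $d_k=d(x_k,x_k')$ exceeds $\delta_1$ both in the past
and in the future. Let $k_-<0<k_+$ be the nearest such times. Then $n=k_+-k_-$ is as large as we wish.

By Lemma~\ref{lem:near}(b), $d_{k_-+1}$ and $d_{k_+-1}$ are at least $\delta^2/C$. By \eqref{eq:max},
the times $k\in(k_-,k_+)$ with $d_k\le\delta^{10}$ form an interval $[i,j]$ with $j-i\ge(1-C\ve)n$. By
Lemma~\ref{lem:near}(b) again, $d_i,d_j\ge\delta^{11}/C$. Now \eqref{eq:max} gives
$|a_{j-1}|\le\max\{\lambda_1|a_j|,\lambda_1^{j-i}\delta^{10}\}$. Since $\ve$ is small, it follows that
$|a_j|=d_j\ge\delta^{12}$. Likewise $|a_{i-1}|\ge\delta^{12}$. So Lemma~\ref{lem:box}(i) applies to
$\sigma^i\bx$ with $n'=j-i$.

Almost every $\bx\in K$ produces infinitely many values of $n$ in this way. By the Borel-Cantelli
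lemma, for infinitely many $n$ some pair $(i,j)$ is produced by a set of $\bx$ of outer measure at
least $n^{-5}$. By the third item, this set contains at least $e^{n(h(\nu)-C\ve)}$ orbits that are
$\delta_1$-separated on $[i,j]$. Their boxes are disjoint. The remaining bounds follow from the second
item and \eqref{eq:contract}.
\end{proof}

\subsection{The large deviation bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(I)}]
\emph{Lower bound.} Take $\nu$, $\ve$, $n$ and the boxes from Lemma~\ref{lem:many}, and put
$\eta=e^{-13\ve n}$. Let $U\in\cW^u$ with $|U|\ge\eta$. In each box let $V\in\cW^s$ be the middle half
of the central curve on which $\alpha^+\circ T^{n'}$ is constant. Lemma~\ref{lem:connect} carries an
arc of $U$ across $V$ in $k\le C\ve n$ steps, with expansion at most $e^{C\ve n}$. The image extends at
least $e^{-C\ve n}\ge\lambda^{n'}$ on both sides of $V$.

Along an unstable curve in the box, $|d\alpha^\pm|\le\lambda^{n'}|d(\alpha^+\circ T^{n'})|$. So the
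image crosses the whole box, and $T^{n'}$ maps this crossing onto a curve of length $\eta$. Keep only
the boxes with the most frequent value of $k$. We obtain disjoint arcs $U_l\subset U$, each mapped by
$T^{k+n'}$ onto a curve of $\cW^u$ of length $\eta$, with
\[
\sum_l\inf_{U_l}\frac1{J_UT^{k+n'}}\ge e^{n(h(\nu)-\chi(\nu)-C\ve)},\qquad
|S_{k+n'}f-n\nu(f)|\le C\ve n\ \text{ on }U_l .
\]
Repeat this on each image, $\lfloor N/n\rfloor$ times in all. Since $f$ is bounded and
$|k+n'-n|\le C\ve n$, we get for large $N$
\begin{equation}\label{eq:lower}
m_U\{|S_Nf/N-\nu(f)|\le C\ve\}\ge e^{N(h(\nu)-\chi(\nu)-C\ve)} .
\end{equation}
A shorter initial curve affects only the first use of Lemma~\ref{lem:connect}. So \eqref{eq:lower}
holds uniformly for curves $U$ of length bounded below. For the same reason we may run the construction
for several ergodic measures in succession. Hence \eqref{eq:lower} also holds when $\nu$ is a finite
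convex combination of ergodic measures with finite $\chi$.

Let $G(b)$ be the infimum of $\chi(\nu)-h(\nu)$ over such combinations with $\nu(f)=b$. We have proved
the lower bound on open sets with rate $G$, for every standard measure. It therefore holds with the
lower semicontinuous envelope of $G$. The function $G$ is convex and its Legendre transform is $P$, so
this envelope is $I$.

\emph{Upper bound.} Fix $\xi$ and $\ve>0$. Let $P_\ve$ be the topological pressure on $X$ of the
continuous function $\phi=\xi\cdot f+\log(\zeta+\ve)$. Let $W$ be admissible. Every regular forward
orbit starting on $W$ extends to an element of $X$. Consider the points of $W$ whose orbits stay
$\ve'$-close to a given $\bx\in X$ up to time $n$. By \eqref{eq:max} and the inequality
$|a_{-1}|\le|a_0|$, the function $\alpha^+\circ T^n$ is injective on this set. So if $\ve'$ is small
enough, this set contributes at most $C_\ve e^{S_n\phi(\bx)+\ve n}$ to $\int_We^{\xi\cdot S_nf}dm_W$.
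Summing over a spanning set gives
\[
\limsup_{n\to\infty}\frac1n\log\sup_W\int_We^{\xi\cdot S_nf}\,dm_W\le P_\ve+\ve .
\]
By the variational principle, $P_\ve=\sup_\nu\{h(\nu)+\nu(\phi)\}$, and $h$ is upper semicontinuous by
expansiveness \cite{Wa}. By compactness and the ergodic decomposition, $P_\ve\to P(\xi)$ as $\ve\to0$.
Chebyshev's inequality now gives the upper bound with rate $I$ on compact sets, for every standard
measure \cite[Theorem 4.5.3]{DZe}. This suffices because $f$ is bounded.

\emph{Symmetry.} Both $\mu$ and $\mu_0$ are standard. The involution $\iota T^n$ changes
$(S_n\Delta,S_n\tau)$ into $(-S_n\Delta,S_n\tau)$. Apply \eqref{eq:transient} to the indicator of the
event that $S_nf/n$ lies in a small ball about $(z,u)$. This gives \eqref{eq:GC}. Varadhan's lemma gives
$e_\mu(a)=\sup_{z,u}\{-aE\cdot z-I(z,u)\}$, and so $e_\mu(a)=e_\mu(1-a)$.

\emph{Continuous time.} Under the flow-invariant measure, the last collision before time $0$ has density
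$\tau/\mu(\tau)\asymp1$ with respect to $\mu$. Whenever $S_n\tau=t+o(t)$, we have
$q(t)-q(0)=S_n\Delta+o(t)$. Put
\[
\hat I(j)=\min\{I(uj,u)/u:\ \inf\tau\le u\le\sup\tau\}.
\]
The lower bound with rate $\hat I$ follows by taking $n=\lfloor t/u\rfloor$. For the upper bound, sum
over the $O(t)$ possible numbers $n$ of collisions, keep the largest term, and pass to a subsequence
along which $t/n$ converges. The symmetry of $\hat I$ follows from \eqref{eq:GC}.
\end{proof}

\section{Proof of Theorems~\ref{thm:strong} and~\ref{thm:fail}}\label{sec:examples}

\subsection{Strong fields}

A beam without head-on collisions can only be cut from its two edges. We show that in most directions
there are too few such cuts to offset the expansion.

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
In this proof all constants are absolute. Put $\eta=R|E|\ge R$. We may assume that $\eta$ is small. Then
$\kappa\ge1/(2R)$ and $\tau\ge1/2$, so
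\begin{equation}\label{eq:small}
\lambda\le\sup\frac{\rho_1}{\ell_0}\le R\Big(\int_0^{1/2}e^{-|E|t}\,dt\Big)^{-1}\le3\eta .
\end{equation}
Let $L=1/(R\sqrt\eta)$, and let $A$ be a large constant to be chosen. We require of the direction of $E$
that no nonzero $k\in\Z^2$ satisfy
\begin{equation}\label{eq:dioph}
\big(|k|\le6/R\text{ and }|k^\perp|\le3/L\big)\quad\text{or}\quad
\big(|k|\le AL\eta\text{ and }|k^\perp|\le AR\big).
\end{equation}
The directions for which some $k$ with $0<|k|\le b$ has $|k^\perp|\le b'$ have measure at most
$\sum_k2\pi b'/|k|\le Cbb'$. So we have excluded a set of measure at most $CA^2\sqrt\eta$.

By the flatness theorem \cite{Hu}, on a planar convex set without integer points some nonzero integer
linear form varies by at most $3$. So the first part of \eqref{eq:dioph} implies that every segment of
length $L$ parallel to $E$ passes within $R/2$ of a lattice point. This gives (A2). Along a flight,
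$|\theta|\in[0,\pi]$ decreases and $|dq^\perp|=|d\theta|/|E|$. On each of the stretches
$|\theta|\le\eta/4$ and $|\theta|\ge\pi-\eta/4$, the coordinate $q^\perp$ therefore varies by at most
$R/4$, so each lasts at most $2L$. The stretch between them lasts at most $2\log(8/\eta)$. Hence
$\tau\le CL$.

Let $W$ be an unstable curve such that $TW$ misses $\{\vf=0\}$. Order the components $W_1,W_2,\dots$ of
$W\setminus\cS_1$ so that the rays move to the left. Each $W_i$ hits one disc $D_i$, and its rays are
either all deflected to the left or all deflected to the right. At the point between $W_i$ and
$W_{i+1}$, the first contact of the ray is a tangency. If the tangent disc is on the right of the ray,
it is $D_i$, and $W_i$ is deflected to the left. If it is on the left, it is $D_{i+1}$, and $W_{i+1}$ is
deflected to the right. So the components deflected to the left form an initial run $W_1,\dots,W_p$.
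For $i<p$, the ray between $W_i$ and $W_{i+1}$ touches $D_i$ and continues freely to $D_{i+1}$. Let
$\gamma_i$ be this continuation, and let $k_i\ne0$ be the difference of the two centers.

By \eqref{eq:small}, $|W_i|\le3\eta|TW_i|\le6\pi\eta$. So from the end of $\gamma_{i-1}$ to the start of
$\gamma_i$, the position jumps by at most $2R$, and $\theta=\alpha-|E|q^\perp$ jumps by at most $C\eta$.
Since $|\theta|$ decreases along each $\gamma_i$,
\[
\sum_i|k_i^\perp|\le\frac{\pi+Cp\eta}{|E|}+2Rp\le\frac{CR}{\eta}(1+p\eta).
\]
Choose the origin so that $1\le q^\parallel\le CL$ on all the $\gamma_i$. Along them
\[
\frac{d}{dt}(q^\parallel\cos\theta)=\cos^2\theta+q^\parallel|E|\sin^2\theta\ge1,
\]
and between them $q^\parallel\cos\theta$ jumps by at most $CL\eta$. This bounds their total length, and
gives $\sum_i|k_i|\le CL(1+p\eta)$. The second part of \eqref{eq:dioph} now yields
\[
p-1\le\sum_i\Big(\frac{|k_i|}{AL\eta}+\frac{|k_i^\perp|}{AR}\Big)\le\frac{C}{A\eta}(1+p\eta).
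\]
For $A$ large and $\eta$ small, $p\le1/(12\eta)$. The same bound holds for the components deflected to
the right. So some $W_i$ has length at least $6\eta|W|$, and $|TW_i|\ge2|W|$ by \eqref{eq:small}.

Unstable curves have length at most $2\pi$, so this doubling cannot go on forever. Hence every unstable
curve, and so every beam, has an image that meets $\{\vf=0\}$.
\end{proof}

\subsection{Trapping along a row of scatterers}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Use Cartesian coordinates $(q_1,q_2)$, and let $\phi$ be the angle of $v$ with the horizontal axis. By
symmetry we may take $E=|E|(\cos\omega,-\sin\omega)$ with $\omega>0$ small. Then
$\dot\phi=-|E|\sin(\phi+\omega)$.

Let $g:\R\to\R$ be smooth, with an integer period $b$ and $|g'|\le\omega/2$. Place discs of radius $R$
with their top points at $(j,g(j)+k)$, $j,k\in\Z$. For $g=0$ this is the square lattice. Put
$y=q_2-g(q_1)$ and $\phi_*=7\sqrt{\omega/R}$. Start the particle with $q_1=0$, $0<y<\omega$ and
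$|\phi|<\omega$. We claim that at all later times
\begin{equation}\label{eq:trap}
-\omega\le\phi\le\phi_*,\qquad -2\omega\le y\le y_*:=\omega+2\phi_*/|E| .
\end{equation}
We argue by induction on the flights, each of which starts with $y\le\omega$.

During a flight, $\phi$ decreases but stays above $-\omega$. Also
$\dot y\le\sin(\phi+\omega)=-\dot\phi/|E|$, which gives $y\le y_*$. For small $\omega$ the particle
therefore stays below the next row of discs. Moreover $dy/dq_1\ge-2\omega$. So if $y\ge0$ at one integer
value of $q_1$, then $y\ge-2\omega$ until the next one. There the particle is not inside a disc, so again
$y\ge0$. This gives the lower bound on $y$.

The flight thus ends on a disc of the same row, at most $3\omega$ below its top, and with $y\le\omega$.
The tangent there makes an angle $\beta$ with the horizontal, where $|\beta|\le3\sqrt{\omega/R}$. The
reflection replaces $\phi\le\beta$ by $2\beta-\phi\in[\phi,2\beta+\omega]$. This proves \eqref{eq:trap}.

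These orbits fill an open subset of $M$. Whenever (A2) holds, Theorem~\ref{thm:steady} gives a steady
state supported in the closed set \eqref{eq:trap}. In it $E\cdot v\ge|E|/2$ at all times. It does not
have full support, so (H) fails. For $g=0$, (A2) holds as soon as $\tan\omega<2R$. This proves (1).

For (2), take $g$ with oscillation $1$. Let $K$ be the union of the discs and the thin bands
$-2\omega\le y-k\le y_*$, $k\in\Z$. No band contains a line. So every line enters a disc or leaves $K$.
By compactness there is $\eta>0$ such that every line enters a disc or contains a point at distance
$\eta$ from $K$. Take any $\Z^2$-periodic finite horizon array of discs, scale it by $1/N$, and add to
the table those of its discs that are disjoint from $K$. For a large integer $N$ the new table has finite
horizon, and the motion in the bands is unchanged. With $\bL=b\Z\times p\Z$, each of the $p$ bands
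carries its own steady state.
\end{proof}

\appendix

\section{Proofs of the Hyperbolic Estimates}\label{app}

The arguments are those used for unforced billiards in \cite[Chapters 4 and 5]{CM}; the grouping by long
ancestors is taken from \cite{DZ}. We include them to show that they require neither an invariant smooth
measure nor a Jacobian close to $1$.

\begin{proof}[Proof of Lemma~\ref{lem:near}]
(a) Along an unstable curve $|d\vf|\ge\frac12dm_W$, so $\cos\vf(x)\ge\eta/C$. By \eqref{eq:y},
$|y_0(t)|\ge t|a_0|$. So the rays of the curve sweep out an $\eta/C$-neighborhood of the part of the
flight that is not close to the two scatterers it joins. These rays are free, so the neighborhood meets
no scatterer. The rest of the flight is a definite distance from all other scatterers.

(b) The free continuation of the flight of $x_0$ enters the scatterer of $x_1$ to a depth at least
$\delta^2/C$. So the free trajectory from $x_0'$ enters it too, within $Cd(x_0,x_0')/\delta$ of $x_1$.
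If $\cl(x_0)\ge\delta$, it meets no other scatterer first. If $\cos\vf_1'\ge\delta$, we may assume by
symmetry that the flight of $x_0'$ is the longer one. Then again it cannot end earlier on another
scatterer.

(c) The condition is that $w_{k+1}-w_k$ have direction $\alpha^+(x_k)$, where $w_k$ is a function of
$\psi_k=(\alpha^+(x_k)+\alpha^-(x_k))/2$. This equation is $C^2$, also at tangencies, and its
linearization is \eqref{eq:jacobi}. Solved for $a_k$, the linearization has nonnegative coefficients with
sum $(\rho_k+\rho_{k+1})/(\rho_k+\rho_{k+1}+\ell_k)$, which is uniformly less than $1$. The implicit
function theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:onestep}]
The ratios $\rho_0/\ell_0$ and $\rho_1/\ell_0$, and the function $s$, are bounded and uniformly Lipschitz
in $(x_0,x_1)$. Hence they are uniformly Lipschitz along each smooth piece of $TW$. By \eqref{eq:slope} and
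\eqref{eq:contract}, a Lipschitz constant $b$ for $\log(1-\zeta)$ on $W$ becomes at most $\lambda^2b+C$ on
$TW$. This gives the first two assertions.

It also shows that $\log\zeta_1-\log\cos\vf_1$ is uniformly Lipschitz on $TW$. In a homogeneity strip,
$\log\cos\vf$ is uniformly $1/3$-H\"older. Summing along the orbit gives the last assertion.

Since $\cS_1$ is transverse to $W$, it cuts $W$ into a bounded number of pieces. The image of each piece
crosses each strip at most once. Suppose $\delta_0$ is small relative to $k_0$. By
Lemma~\ref{lem:near}(b), all points of $W$ that land in the central strip land close together on one
scatterer. No scatterer fits between their flights, so they form a single arc. Thus the sum in
\eqref{eq:onestep} is at most $\lambda^{2/3}+C\sum_{k\ge k_0}k^{-4/3}$, which is less than $1$ for large
$k_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
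By \eqref{eq:contract} and \eqref{eq:dual}, both weights are at most $C\prod_{k=1}^n\bar\zeta(x_k)$. A
curve that is not long does not arise from subdivision, and subdivision in the last step costs a bounded
factor. So iterating \eqref{eq:onestep} gives the first assertion. For \eqref{eq:growth}, group the
curves by their most recent long ancestor. By bounded distortion, the long curves of $\cG_k(W)$ have total
weight at most $C\int_We^{-aS_ks}dm_W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:manifolds}]
Each curve of $\cG_n(W)$ is cut by $\cS_1$ into a bounded number of pieces. By Lemma~\ref{lem:near}(a),
$\cl<\ve$ only within $C\ve$ of their ends. So the first bound in \eqref{eq:tails} follows from
$Y_n^0\le C$. In particular almost every point of $W$ is tempered.

Pull back to $x$ the line $\alpha^+=\text{const}$ through $T^Nx$. The $n$th image of an arc of radius $\ve$
about $x$ has radius at most $\lambda^n\ve$, and by \eqref{eq:y} its rays stay within $C\lambda^n\ve$ of
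the flight of $T^nx$. So the arc is not cut if $\cl(T^nx)>C\lambda^n\ve$ for all $n$. Letting
$N\to\infty$ gives a stable manifold with
\[
r^s(x)\ge C^{-1}\inf_{n\ge0}\lambda^{-n}\cl(T^nx).
\]
It is unique by \eqref{eq:max}. The second bound in \eqref{eq:tails} follows by summing the first. For two
points of a stable manifold, the $n$th clearances differ by at most $C\lambda^n$, so both points are
tempered if one is.

Let $x\in W$ and $x'\in W'$ lie on one stable manifold. By temperedness, for large $n$ the arcs of radius
$\lambda^{n/2}$ about $T^nx$ in $T^nW$, and of radius $2\lambda^{n/2}$ about $T^nx'$ in $T^nW'$, are smooth
and pull back with bounded distortion. By temperedness and \eqref{eq:contract}, the ratio
$J_WT^n(x)/J_{W'}T^n(x')$ is bounded above and below in $n$. Holonomy maps the points of the first
pulled-back arc into the second. So there are arbitrarily small intervals centered at $x$ whose holonomy
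images have length at most $C(x)$ times their own. By the Besicovitch covering lemma, holonomy preserves
null sets. Applying this to the lines $\alpha^-=\text{const}$ and using Fubini's theorem gives the last
assertion.
\end{proof}

\end{document}
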